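\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\bR}{\mathbf R}
\newcommand{\bS}{\mathbf S}
\newcommand{\bxi}{\boldsymbol\xi}
\newcommand{\cyc}{\mathbf c\,}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\EE}{\mathrm E}
\newcommand{\kk}{\mathrm k}
\newcommand{\eps}{\varepsilon}
\newcommand{\ff}{\varphi}
\DeclareMathOperator{\Tr}{Tr}
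\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spec}{sp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Mesoscopic fluctuations and cyclic Fock space]
{Mesoscopic Fluctuations of Polynomials in Gaussian Random Matrices
and Cyclic Fock Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Mingo and Speicher described the global fluctuations of polynomials in
Gaussian random matrices by the inner product of a cyclic Fock space. We
show that this description persists on mesoscopic scales, for every
self-adjoint polynomial with matrix coefficients in independent GUE
matrices. It holds down to the scale $N^{-2/3+\gamma}$ at every point of
the spectrum, singular points included, and down to $N^{-1+\gamma}$ away
from finitely many points. Neither exponent can be improved. We also show
that the norm of every polynomial in GUE matrices converges at the
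Tracy--Widom rate $N^{-2/3+\gamma}$.
\end{abstract}

\maketitle

\section{Introduction}

A self-adjoint polynomial $P$ in independent $N\times N$ Gaussian random
matrices has two operator models. By Voiculescu's theorem \cite{Voi1}, its
eigenvalue distribution converges to the distribution of the same
polynomial in semi-circular operators on the full Fock space. By the
theorem of Mingo and Speicher \cite[Theorem 5.3]{MS}, the fluctuations of
$\Tr f(P)$, for a fixed polynomial $f$, are described by a vector in the
cyclic Fock space. We ask how far the second model reaches when $f$ varies
with $N$ and lives on a short interval, of length $\eta$. For one GUE
matrix the limits are set by the spacing of the eigenvalues, which is
$N^{-1}$ in the bulk and $N^{-2/3}$ at the edge. We will show that both
exponents are reached for all polynomials.

Let us recall what is known. For fixed analytic or smooth test functions
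there is a well developed theory; see \cite{DMB,DM,Par,CN}. On short scales
in the bulk, Erd\H os, Kr\"uger, and Nemish \cite{EKN} proved the local law
for polynomials under two conditions on the Dyson equation. Kr\"uger and
Nemish \cite{KN} proved the mesoscopic central limit theorem in the bulk
for linear pencils satisfying a flatness assumption, and announced a
companion paper on polynomials; see \cite{EL} for correlated matrices.
Very recently, Guionnet, Huang, and Wang \cite{GHW} showed that the
conditions of \cite{EKN} fail at only finitely many energies. Outside a
finite set they obtained a two-resolvent law and sine kernel statistics
for scalar polynomials which are not composite.

The exceptional energies include the edges, and much less is known about
them. Mesoscopic fluctuations at an edge have been found for particular
models, see e.g.\ \cite{LSX}. For a general polynomial even the position of
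the largest eigenvalue has, to our knowledge, been controlled only on the
scale $N^{-1/2}$, by Parraud \cite{Par} and by Chen, Garza-Vargas, and van
Handel \cite{CGH}. The scale $N^{-2/3}$ was reached for quadratic
polynomials in \cite{FKN} and for small perturbations of linear ones in
\cite{FG}. The usual approach requires the shape of the density and the
stability of the Dyson equation near the singular point, and these are not
known in general.

Our approach needs neither. We write the linearized resolvent as the
generating series $\sum_w A_w\otimes W(w)$ of the Wick products. An
inequality on Fock space (Lemma \ref{transport}) then shows how the norm on
the coefficients has to change along a Brownian motion for the estimates
to close. The only input from the free model is the trivial bound on its
resolvent.

Several of our tools come from elsewhere. Linearization is due to
\cite{HT,And}, and the use of matrix Brownian motion for fluctuations to
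Cabanal-Duvillard \cite{C-D}. Our flow is the method of characteristics,
see \cite{SW,CES}. The treatment of products of resolvents as a hierarchy,
whose linear part is solved exactly, follows Yau and Yin \cite{YY}. The
use of algebraicity to obtain a finite exceptional set appears in
\cite{GHW}. Unlike \cite{EKN,KN,GHW,FKN}, we consider only Gaussian
entries, and we make no claim about microscopic statistics.

The paper is arranged as follows. In section 3 we state the two main
results, Theorem \ref{main1} on fluctuations and Theorem \ref{main2} on the
spectrum, and apply them to Wishart matrices. Section 4 contains the
calculations on Fock space. In section 5 we prove an abstract limit
theorem, from which the main results are derived in section 6. In section
7 we compute the limiting variance in the bulk.

\section{Preliminaries}

\subsection{Some general notation}

Throughout, $X=(X_1,\dots,X_r)$ are independent $N\times N$ GUE matrices,
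with entries of variance $1/N$. We write $M_m$ for the complex $m\times m$
matrices and $\Tr$ for the un-normalized trace. On a tensor product with
first factor $M_m$, the partial trace over that factor is $\Tr_m$. On
$M_m\otimes M_N$, the normalized partial trace over $M_N$ is $\tr$. We
identify $B\in M_m$ with $B\otimes 1$.

For a tuple $A=(A_1,\dots,A_r)$ and a word $w=w_1\cdots w_n$ in
$1,\dots,r$ we put $A_w=A_{w_1}\cdots A_{w_n}$ and
$A\cdot x=\sum_iA_i\otimes x_i$. The reversed word is $w^*$. We will often
use that $BB^*\le C$ implies $B=C^{1/2}U$ with a contraction $U$.

Classical cumulants are denoted by $\kk_n$. We write $a\lesssim b$ for
$a=O(b)$. An event has \emph{overwhelming probability} if its complement
has probability $O(N^{-n})$ for every $n$. We write $a\prec b$, or
$a=O_\prec(b)$, if for every $\kappa>0$ we have $|a|\le N^\kappa b$ with
overwhelming probability.

\subsection{Full and cyclic Fock space}

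Let $\cF$ be the full Fock space over $\CC^r$, with orthonormal basis
$(e_w)$, vacuum $\Omega$, and creation operators $l_ie_w=e_{iw}$. The
operators $s_i=l_i+l_i^*$ form a semi-circular family $s$. The vacuum state
$\tau$ is a faithful trace on the $C^*$-algebra $\cA$ which they generate.
We also write $\tau$ for $\mathrm{id}\otimes\tau$ on $M_m\otimes\cA$, and put
$\|y\|_2^2=\Tr\tau(y^*y)$.

The Wick product $W(w)$ is the polynomial in $s$ with $W(w)\Omega=e_w$. One
has $W(w)^*=W(w^*)$ and
\begin{equation}\label{wick}
W(w)=\sum_{j=0}^n l_{w_1}\cdots l_{w_j}l^*_{w_{j+1}}\cdots l^*_{w_n}.
\end{equation}
Estimating each $j$ separately gives the Haagerup--Bo\.zejko inequality
(see \cite{BS}). Applied entrywise, it says that for $B_w\in M_m$
\begin{equation}\label{haagerup}
\Big\|\sum_{|w|=n}B_w\otimes W(w)\Big\|\le(n+1)
\Big(\sum_{|w|=n}\Tr B_w^*B_w\Big)^{1/2}.
\end{equation}

The cyclic Fock space of \cite{MS} is spanned by the classes $[w]$ of words
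under rotation, and $\la[w],[w']\ra_{\rm cyc}$ is the number of rotations
which take $w$ to $w'$. We work in its Hilbert space completion. The map
$\cyc$ is defined by $\cyc\Omega=0$, $\cyc e_i=[i]$, and
\begin{equation}\label{cdef}
\cyc e_w=[w]+\delta_{w_1w_n}\,\cyc e_{w_2\cdots w_{n-1}}\qquad(n\ge2).
\end{equation}
Theorem 5.3 of \cite{MS} says that for polynomials $q,q'$
\begin{equation}\label{ms}
\lim_{N\to\infty}\kk_2\{\Tr q(X),\overline{\Tr q'(X)}\}
=\la\cyc q(s)\Omega,\cyc q'(s)\Omega\ra_{\rm cyc}.
\end{equation}

\subsection{Linearization}\label{linearization}

Let $P\in M_d(\CC\la x_1,\dots,x_r\ra)$ be self-adjoint. A
\emph{linearization} of $P$ is a pencil $Z(z)-K\cdot x$, where
$K_0,\dots,K_r\in M_m$ are self-adjoint and $Z(z)=K_0+z(1_d\oplus0)$, with two
properties. Its lower right block is an invertible scalar matrix times a
matrix which is unipotent triangular in some basis. The Schur complement
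of this block is $z-P(x)$.

Linearizations exist \cite{HT,And}. Indeed, write $P=P_0+P_0^*$ and, one
monomial at a time, $P_0=a(1-n(x))^{-1}b$ with scalar matrices $a,b$ and a
strictly triangular linear $n(x)$. Then take
\[
\begin{pmatrix}z&a&b^*\\ a^*&0&1-n(x)^*\\ b&1-n(x)&0\end{pmatrix}.
\]

By Schur's formula, $(z-P)^{-1}$ is a corner of the inverse of the pencil,
and
\begin{equation}\label{trivial}
\|(Z(z)-K\cdot s)^{-1}\|\lesssim1+\dist(z,\spec P(s))^{-1}.
\end{equation}
Recall from \cite{FK} that $\Tr\tau\log|y|$ is additive on products of
invertible elements, and that its derivative is
$\re\Tr\tau(y^{-1}\dot y)$. It vanishes on unipotent triangular matrices.
Hence
\begin{equation}\label{lindet}
\Tr\tau\log|Z(z)-K\cdot x|=\Tr\tau\log|z-P(x)|+\text{const}
\end{equation}
for non-real $z$ and self-adjoint $x\in\cA^r$. The same holds, with the same
constant, in $(M_N,\tr)$.

\section{Mesoscopic fluctuations and cyclic Fock space}

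\subsection{Semi-circular case}

We first have to attach a vector in cyclic Fock space to a function which
is not a polynomial. Let $\partial_ix_w=\sum_{w=uiv}x_u\otimes x_v$ be the
free difference quotient and $\nabla_ix_w=\sum_{w=uiv}x_vx_u$ the cyclic
derivative. Put $\Gamma_te_w=t^{|w|/2}e_w$. The following identity is in
substance known, compare \cite{C-D,Voi2}.

\begin{lemma}\label{gradient}
For polynomials $q,q'$ we have
\[
\la\cyc q(s)\Omega,\cyc q'(s)\Omega\ra_{\rm cyc}
=\sum_i\int_0^1\la\Gamma_t\nabla_iq(s)\Omega,\Gamma_t\nabla_iq'(s)\Omega\ra\,dt.
\]
\end{lemma}

\begin{proof}
The three-term recursion for Wick products gives by induction
$\partial_iW(w)=\sum_{w=uiv}W(u)\otimes W(v)$. We also have
$W(vj)W(ku)=W(vjku)+\delta_{jk}W(v)W(u)$. Thus, for $|w|=n\ge2$,
\[
\nabla_iW(w)=\sum_{w=uiv}W(vu)+\delta_{w_1w_n}\nabla_iW(w_2\cdots w_{n-1}).
\]
Comparison with \eqref{cdef} shows that
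$\nabla_iq(s)\Omega=\iota_i\cyc q(s)\Omega$, where
$\iota_i[w]=\sum_{w=uiv}e_{vu}$. Finally,
$\sum_i\la\iota_i[w],\iota_i[w']\ra=n\la[w],[w']\ra_{\rm cyc}$ and
$\int_0^1t^{n-1}dt=1/n$.
\end{proof}

For a self-adjoint $P=\sum_wp_w\otimes x_w$ and a real $f\in C^1(\RR)$ put
\[
g_i(f,P)=\sum_w\sum_{w=uiv}s_v\Tr_d\big(f'(P(s))p_w\big)s_u .
\]
This is the gradient at $s$ of $x\mapsto\Tr\tau f(P(x))$ on self-adjoint
tuples. If $f$ is a polynomial, it equals $\nabla_i\Tr_df(P)(s)$. By Lemma
\ref{gradient}, the vector
\[
v(f,P):=\cyc\Tr_d\big(f(P(s))\big)\Omega
\]
then has norm $\lesssim\sup_{\spec P(s)}|f'|$. We extend it by continuity to
all $f\in C^1(\RR)$, and obtain
\begin{equation}\label{vinner}
\la v(f,P),v(\tilde f,\tilde P)\ra_{\rm cyc}
=\sum_i\int_0^1\la\Gamma_tg_i(f,P)\Omega,
\Gamma_tg_i(\tilde f,\tilde P)\Omega\ra\,dt .
\end{equation}

\begin{definition}
A sequence $f=f_N$ of smooth real functions has \emph{scale}
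$\eta=\eta_N\in(0,1]$ if the supports lie in a fixed compact set and have
diameter $O(\eta)$, and $\|f^{(n)}\|_\infty=O(\eta^{-n})$ for each $n\ge0$.
\end{definition}

\begin{theorem}\label{main1}
To every self-adjoint matrix polynomial $P$ belongs a finite set
$\Sigma(P)\subset\RR$ such that the following holds. Let $P_1,\dots,P_p$ be
such polynomials and let $f_j$ have scale $\eta_j$. Put
\[
F_j=\Tr f_j(P_j(X))-N\Tr\tau f_j(P_j(s)),\qquad v_j=v(f_j,P_j).
\]
Let $\eps_j=(N\eta_j)^{-1}$ if the supports of $f_j$ stay at a fixed positive
distance from $\Sigma(P_j)$, and $\eps_j=(N\eta_j^{3/2})^{-1}$ otherwise.
Assume that $\eps=\max_j\eps_j\le N^{-\gamma}$ for some $\gamma>0$. Then for
every $\kappa>0$
\begin{align*}
\kk_2\{F_i,F_j\}&=\la v_i,v_j\ra_{\rm cyc}+O(N^\kappa\eps),\\
\kk_n\{F_{j_1},\dots,F_{j_n}\}&=O(N^\kappa\eps)\qquad(n\ne2).
\end{align*}
More generally, let $\theta\in\RR^p$, let $h\in C^2(\RR)$ have a polynomially
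bounded second derivative, and let $\zeta$ be a standard Gaussian variable.
Then
\begin{equation}\label{clt}
\EE\,h\Big(\sum_j\theta_jF_j\Big)
=\EE\,h\Big(\Big\|\sum_j\theta_jv_j\Big\|_{\rm cyc}\zeta\Big)+O(N^\kappa\eps).
\end{equation}
Moreover $\|v_j\|_{\rm cyc}^2\lesssim\log N$.
\end{theorem}

Taking $\eta_j=1$ and $f_j(x)=x$ on a large interval, one recovers
\eqref{ms}. Our second result locates the spectrum on the same scale
$N^{-2/3}$.

\begin{theorem}\label{main2}
Let $P$ be a self-adjoint matrix polynomial and $\gamma>0$. With
overwhelming probability
\[
\spec P(X)\subset\spec P(s)+[-N^{-2/3+\gamma},N^{-2/3+\gamma}].
\]
For every matrix polynomial $Q$, self-adjoint or not,
\[
\big|\,\|Q(X)\|-\|Q(s)\|\,\big|\prec N^{-2/3}.
\]
\end{theorem}

Both theorems will be proved in section 6.

\begin{remark}
The exponents are optimal. For Theorem \ref{main2} this is the
Tracy--Widom law. For Theorem \ref{main1} take $P=x_1$ and rescale a fixed
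bump $f\ge0$, either to width $N^{-2/3}$ around $2$ or to width $N^{-1}$
around $0$. Then $F\ge-N\tau f(s_1)$ is bounded below. If
$f(2\cos\alpha)=a_0+2\sum_na_n\cos n\alpha$, then
$\|v\|_{\rm cyc}^2=\sum_nna_n^2$ by \cite[\S8.1]{MS}. This is the squared
$H^{1/2}$ seminorm of a rescaled bump, so it stays away from $0$. Thus $F$ is
not close to a Gaussian variable of that variance. At a particular
singular point, such as a hard edge, the true threshold can be smaller
than $N^{-2/3}$.
\end{remark}

\subsection{Compound Poisson case}

Fix $k$ and let $\mathcal D=M_k$, with its normalized trace. Let $Y$ be a
$kN\times kN$ matrix of independent complex Gaussian entries of variance
$1/(kN)$. For $d\in\mathcal D$ consider the compound Wishart matrix
$Y^*(d\otimes1_N)Y$. Its model in \cite{MS} is an operator $p(d)$ on the Fock
space over $\mathcal D$, which comes with its own map $\cyc$.

\begin{corollary}
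Theorems \ref{main1} and \ref{main2} hold for polynomials $Q$ in compound
Wishart matrices with $d_1,\dots,d_n\in\mathcal D$. Here $s$ is replaced by
$(p(d_1),\dots,p(d_n))$, the centering carries the factor $kN$, and $v(f,Q)$
is the continuous extension to $C^1$ of
$f\mapsto\cyc f(Q(p(d_1),\dots,p(d_n)))\Omega$.
\end{corollary}

\begin{proof}
The $N\times N$ blocks of $Y$ can be written as $(X_{ab}+iX'_{ab})/\sqrt{2k}$
with independent GUE matrices. So $Q$ becomes a $k\times k$ matrix
polynomial in GUE matrices, and the two theorems apply. For polynomial
test functions the inner products in the two cyclic Fock spaces agree,
since by \eqref{ms} and \cite[\S3.2, \S7.2]{MS} both give the limiting
covariance. Hence the extensions exist and have the same inner products.
\end{proof}

Orthogonal projections $d_i$ give independent Wishart matrices with
rational aspect ratios.

\section{Realization of resolvents on Fock space}

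\begin{notation}
For $A\in M_m^r$ we define maps on $M_m$ by
\[
\Phi(B)=\sum_iA_iBA_i^*,\qquad\Phi^*(B)=\sum_iA_i^*BA_i,\qquad
\Psi(B)=\sum_iA_iBA_i .
\]
We call $A$ \emph{stable} if $\Phi$ has spectral radius less than $1$. The
same is then true of $\Phi^*$ and, by the Cauchy--Schwarz inequality, of
$\Psi$. For $t\in[0,1]$ we put
\[
L_t(x)=1-A\cdot x+t\Psi(1).
\]
\end{notation}

Let $A$ be stable. Since $l_i^*l_j=\delta_{ij}$, we have
$L_t(\sqrt t\,s)=(1-\sqrt tA\cdot l^*)(1-\sqrt tA\cdot l)$. Both factors are
invertible, because $\|(A\cdot l)^n\|^2=\|\Phi^{*n}(1)\|$ and
$\|(A\cdot l^*)^n\|^2=\|\Phi^n(1)\|$. By \eqref{wick},
\begin{equation}\label{series}
\begin{split}
\bR_t:=L_t(\sqrt t\,s)^{-1}&=(1-\sqrt tA\cdot l)^{-1}(1-\sqrt tA\cdot l^*)^{-1}\\
&=\sum_wt^{|w|/2}A_w\otimes W(w).
\end{split}
\end{equation}
In particular $\tau(\bR_t)=1$ and
\begin{equation}\label{twopoint}
\begin{gathered}
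\tau(\bR_tB\bR_t^*)=(1-t\Phi)^{-1}B,\qquad
\tau(\bR_t^*B\bR_t)=(1-t\Phi^*)^{-1}B,\\
\tau(\bR_tB\bR_t)=(1-t\Psi)^{-1}B .
\end{gathered}
\end{equation}
As $\tau(\bR_ts_i)=\sqrt tA_i$, the derivative of
$\Tr\tau\log|L_t(\sqrt t\,s)|$ in $t$ is $\frac12\re\Tr\Psi(1)$. Therefore
\begin{equation}\label{freedet}
\Tr\tau\log|L_1(s)|=\tfrac12\re\Tr\Psi(1).
\end{equation}

Every invertible pencil can be brought into this form.

\begin{lemma}\label{factor}
Let $Z,K_1,\dots,K_r\in M_m$ be such that $G=(Z-K\cdot s)^{-1}$ exists. Put
$M=\tau(G)$ and $A_i=MK_i$. Then
\begin{equation}\label{dyson}
\Big(Z-\sum_iK_iMK_i\Big)M=1,
\end{equation}
the tuple $A$ is stable, and $M(Z-K\cdot x)=L_1(x)$.
\end{lemma}

\begin{proof}
Let $\rho_i$ be the right annihilation operator, which removes a final
letter $i$, and let $\Pi_\Omega$ be the projection onto $\Omega$. Then
$[\rho_i,s_j]=\delta_{ij}\Pi_\Omega$, so $[\rho_i,G]=GK_i\Pi_\Omega G$. Write
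$G\Omega=\sum_wG_w\otimes e_w$. Applying the commutator to $\Omega$ gives
$G_{wi}=G_wK_iM$, hence $G_w=A_wM$. Now \eqref{dyson} is the identity
$\tau((Z-K\cdot s)G)=1$. It shows that $M$ is invertible and that
$MZ=1+\Psi(1)$. Finally, $\sum_n\Phi^n(MM^*)=\tau(GG^*)$ converges, so
$\|\Phi^n\|=\|\Phi^n(1)\|\to0$.
\end{proof}

A \emph{weight} is a pair $(D,C)$ of positive semidefinite matrices in
$M_m$. For $0\le t\le u\le1$ its \emph{transport} from $u$ to $t$ is given by
\[
D^{t,u}=(1-t\Phi^*)(1-u\Phi^*)^{-1}D=D+(u-t)\Phi^*(1-u\Phi^*)^{-1}D
\]
and by the same formula for $C^{t,u}$, with $\Phi$ in place of $\Phi^*$.
Transports compose and preserve the order, and $D^{t,u}$ decreases to $D$
as $t$ increases to $u$. From the definition,
\begin{equation}\label{lyap}
\begin{split}
(u-t)\,\Phi^*(1-t\Phi^*)^{-1}D^{t,u}&\le D^{t,u},\\
(u-t)\,\Phi(1-t\Phi)^{-1}C^{t,u}&\le C^{t,u}.
\end{split}
\end{equation}
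A weight can grow a great deal under transport. The next lemma shows that
the resolvent shrinks enough to make up for this, on both sides at once.

\begin{lemma}\label{transport}
For a stable tuple and any weight,
\[
\|(D^{t,u})^{1/2}\,\bR_t\,(C^{t,u})^{1/2}\|\le2\,\|D^{1/2}\,\bR_u\,C^{1/2}\|.
\]
\end{lemma}

\begin{proof}
Adjoin primed letters $1',\dots,r'$ with creation operators $l_i'$, and let
$\Pi$ be the projection of the larger Fock space onto $\cF$. Put
\[
a=\sqrt tA\cdot l,\quad a'=\sqrt{u-t}\,A\cdot l',\quad
b=\sqrt tA\cdot l^*,\quad b'=\sqrt{u-t}\,A\cdot l'^*.
\]
Since $\sqrt t\,s+\sqrt{u-t}\,s'$ is a semi-circular family of variance $u$,
the operator $T=(1-a-a')^{-1}(1-b-b')^{-1}$ is a copy of $\bR_u$.

Let $\beta$ run over the words which consist of one primed letter followed
by an unprimed word, and put $V_\beta e_w=e_{w\beta}$. These isometries
commute with all left creation operators, and
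$\sum_\beta V_\beta V_\beta^*=1-\Pi$. As $\Pi$ commutes with $a$ and $b$, we get
\begin{align*}
T-\sum_\beta V_\beta TV_\beta^*&=(1-a-a')^{-1}\,\Pi\,(1-b-b')^{-1}\\
&=Q_+\Pi\,(1-a)^{-1}(1-b)^{-1}\,\Pi Q_-,
\end{align*}
where $Q_+=1+(1-a-a')^{-1}a'$ and $Q_-=1+b'(1-b-b')^{-1}$. The middle factor
is $\bR_t$ acting on $\CC^m\otimes\cF$.

The expansions of $Q_+$ and $Q_-^*$ involve only creation operators of
words which are empty or end in a primed letter. These map $\cF$
isometrically onto mutually orthogonal subspaces. Therefore
\[
\Pi Q_+^*DQ_+\Pi=D^{t,u}\otimes\Pi,\qquad\Pi Q_-CQ_-^*\Pi=C^{t,u}\otimes\Pi .
\]
So the left side of the assertion equals the norm of
$D^{1/2}(T-\sum_\beta V_\beta TV_\beta^*)C^{1/2}$, which is at most
$2\|D^{1/2}TC^{1/2}\|$.
\end{proof}

We will also need the function
\[
\ff_{D,C}(x)=\Tr\big(D\,(1-x\Phi)^{-1}C\big)=\|D^{1/2}\bR_xC^{1/2}\|_2^2,
\]
which has non-negative Taylor coefficients. For $x\le1$ put $x^+=(1+x)/2$.

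\begin{lemma}\label{doubling}
Let $\ff=\ff_{D,C}$ and $\frac12\le x<1$. Then $\ff(x^+)\lesssim\ff(x)$ and
$\ff'(x)\lesssim\ff(x)/(1-x)$, with constants depending only on $m$.
\end{lemma}

\begin{proof}
Write $\ff=p/q$, where $q(y)=\det(1-y\Phi)=\prod_j(1-y\lambda_j)$ and
$\deg p<m^2$. Since $|1-x\lambda_j|\ge1-x$, we have $|q|\le2^{m^2}|q(x)|$ on
$[2x-1,x]$, and $|q(x^+)|\ge2^{-m^2}|q(x)|$. As $\ff$ is non-negative and
increasing, $|p|\lesssim|q(x)|\ff(x)$ on $[2x-1,x]$. The degree of $p$ is
bounded, so the same bound holds at $x^+$ with a larger constant. This is
the first claim. The second follows by convexity.
\end{proof}

\section{Controlled tuples and abstract limit theorems}

We now isolate what the probabilistic argument needs from the free model.

\begin{definition}\label{control}
Let $A$ be stable and let $\Lambda:[0,1]\to(0,\infty)$ be continuous. We say
that $A$ \emph{splits through} $C,D$ at time $t$ if
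$A_i=\Lambda_tC^{1/2}U_iD^{1/2}$ with contractions $U_i$. We say that $A$ is
\emph{controlled}, with constant $c$ and rate $\Lambda$, if there are sets
$\cW_t$ of weights with the following properties.
\begin{enumerate}
\item[(i)] $\|D^{1/2}\bR_tC^{1/2}\|\le c$ for $(D,C)\in\cW_t$.
\item[(ii)] If $t\le u$ and $(D,C)\in\cW_u$, then
$(c^{-1}D^{t,u},C^{t,u})\in\cW_t$.
\item[(iii)] For $(D,C)\in\cW_t$ there are $C',D'$ such that $(D,C')$ and
$(D',C)$ belong to $\cW_t$ and $A$ splits through $C',D'$.
\item[(iv)] Each $\cW_t$ contains a weight $(D,C)$ such that $A$ splits
through $C,D$, and $\cW_1$ contains a pair of invertible matrices.
\end{enumerate}
\end{definition}

If $A$ is controlled, then so is $A^*=(A_i^*)$, with the weights $(C,D)$.
Its resolvent is $\bR_t^*$. A direct sum of controlled tuples is controlled
by the direct sums of the weights, with the maximum of the rates. (To have
a common constant in (ii), first add to each $\cW_t$ all smaller weights.)

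\begin{notation}
Let $X(t)$ be a tuple of independent Hermitian Brownian motions with
$X(0)=0$ and $X(1)=X$. Thus $dX_i\,B\,dX_j=\delta_{ij}\tr(B)\,dt$. Put
$R_t=L_t(X(t))^{-1}$ whenever this exists. A \emph{letter} at time $t$ is a
matrix $D^{1/2}R_tC^{1/2}$ with $(D,C)\in\cW_t$.

We call $(B_1,\dots,B_k)$ \emph{admissible} at time $t$ if
$B_j=C_j^{1/2}U_jD_{j+1}^{1/2}$ with $(D_j,C_j)\in\cW_t$ and contractions
$U_j$, indices being read modulo $k$. Then $\Tr(R_tB_1\cdots R_tB_k)$ is the
trace of an alternating product of $k$ letters and $k$ contractions. We
call it a \emph{chain} of length $k$. Put
\[
\delta_t(B_1,\dots,B_k)=\Tr(R_tB_1\cdots R_tB_k)
-N\Tr\tau(\bR_tB_1\cdots\bR_tB_k),
\]
and let $\Delta_k(t)$ be the supremum of $|\delta_t|$ over all admissible
$k$-tuples.
\end{notation}

The meaning of (iii) is that $D^{1/2}R_tA_iR_tC^{1/2}$ is $\Lambda_t$ times a
product of two letters and a contraction.

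\begin{theorem}\label{chains}
Fix $m,c$, and $\gamma>0$. Let $A\in M_m^r$, which may depend on $N$, be
controlled with constant $c$ and a rate satisfying
\[
\Lambda_t\le N,\qquad\eps:=\frac1N\int_0^1\Lambda_t^2\,dt\le N^{-\gamma}.
\]
Then, with overwhelming probability, $R_t$ exists for all $t\in[0,1]$.
Moreover $\sup_t\Delta_k(t)\prec1$ for every $k$, and the supremum of the
norms of all letters is $\prec1$. These estimates are uniform in $A$.
\end{theorem}

\begin{proof}
Replacing $A$ by $A\oplus A^*$, we may assume that the adjoint of a letter
is a letter, up to conjugation by a permutation matrix. Fix an even
integer $\ell\ge4/\gamma$ and put $\lambda=N^{1/\ell}$, so that
$\eps\le\lambda^{-4}$. Let $\mathsf H(u)$ be the event that for all $t\le u$
the matrix $R_t$ exists and $\Delta_k(t)\le\lambda^k$ for $k\le\ell$.

On $\mathsf H(u)$, a letter $x$ at time $t\le u$ satisfies
$\Tr(xx^*)^{\ell/2}\lesssim N=\lambda^\ell$, by (i). Together with H\"older's
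inequality for $k>\ell$, this gives
\begin{equation}\label{apriori}
\|x\|\lesssim\lambda,\qquad\Delta_k(t)\lesssim\lambda^k\quad\text{for every fixed }k .
\end{equation}
Since $\ell$ can be taken arbitrarily large, it suffices to show that
$\mathsf H(1)$ has overwhelming probability. By (ii) and (iv) there is a
deterministic bound for $\|R_t\|$ on $\mathsf H(u)$. Stochastic integrals
are understood to be stopped when this bound is exceeded.

\emph{Step 1: the evolution of a chain.} Fix $u$, $k\le\ell$, and a tuple
$(B_j)$ admissible at time $u$. For $t\le u$ put
\[
B_j(t)=(1-t\Psi)(1-u\Psi)^{-1}B_j=\sum_w\pi_wA_wB_jA_{w^*},
\]
where $\pi_\emptyset=1$ and $\pi_w=(u-t)u^{|w|-1}$ otherwise. The sum is the
product of the row $(\pi_w^{1/2}A_wC_j^{1/2})_w$, the diagonal matrix with
entries $U_j$, and the column $(\pi_w^{1/2}D_{j+1}^{1/2}A_{w^*})_w$. Hence
\[
B_j(t)=(C_j^{t,u})^{1/2}\,U_j(t)\,(D_{j+1}^{t,u})^{1/2},\qquad\|U_j(t)\|\le1.
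\]
By (ii), this tuple is admissible at time $t$ up to a constant factor. In
Steps 1 and 2 we now abbreviate $B_j(t),U_j(t),C_j^{t,u},D_j^{t,u},R_t$ to
$B_j,U_j,C_j,D_j,R$.

Put $Y=\tr R-1$ and $S_{ij}=\tr(RB_iR\cdots B_{j-1}R)$. Here the indices run
cyclically, and $S_{ii}$ contains all $k$ matrices $B$. Let $\bS_{ij}$ be
the same expression in $\tau$ and $\bR$, and put
$\cE_{ij}=S_{ij}-\bS_{ij}$. It\^o's formula gives
\[
dR=R\,(A\cdot dX)\,R+R\,\Psi(Y)\,R\,dt .
\]
So, apart from the terms with $\dot B_j$, the drift of
$\Tr(RB_1\cdots RB_k)$ is
\[
N\sum_{i<j}\Tr\big(S_{ji}\Psi(S_{ij})\big)+N\sum_i\Tr\big(S_{ii}\Psi(Y)\big).
\]
Its martingale part is $d\cM=\sum_a\Tr(\zeta_a\,dX_a)$, where
\[
\zeta_a=\sum_j\Tr_m(RB_jR\cdots B_{j-1}RA_a).
\]

The free chain has the same drift, with $\bS$ for $S$ and $0$ for $Y$. This
is the free It\^o formula \cite{BS}. It follows directly from
$\tau(s_ay)=(\tau\otimes\tau)(\partial_ay)$, which holds for rational
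expressions $y$ by the commutator relation used in Lemma \ref{factor}.
Subtracting, and using $\Tr(B\Psi(B'))=\Tr(\Psi(B)B')$, we obtain
\begin{align}
d\delta_t={}&d\cM+\sum_j\delta_t(B_1,\dots,\dot B_j,\dots,B_k)\,dt\notag\\
&+\Big[\sum_{i\ne j}\delta_t\big(B_j,\dots,B_{i-1},\Psi(\bS_{ij})\big)
+\sum_i\delta_t\big(\Psi(\bS_{ii})\big)\Big]dt\label{linear}\\
&+N\Big[\sum_{i<j}\Tr\big(\cE_{ji}\Psi(\cE_{ij})\big)
+\sum_i\Tr\big(\cE_{ii}\Psi(Y)\big)\Big]dt.\label{quadratic}
\end{align}
If $\bS_{ij}$ contains just one matrix $B_i$, then \eqref{twopoint} gives
$\Psi(\bS_{ij})=\Psi(1-t\Psi)^{-1}B_i=-\dot B_i$. These $k$ terms of
\eqref{linear} cancel the terms with $\dot B$. All other terms of
\eqref{linear} have length at most $k-1$, and there are none if $k=1$.

\emph{Step 2: estimates on $\mathsf H(u)$.} Consider first a term
$N\Tr(\cE_{ji}A_a\cE_{ij}A_a)$ of \eqref{quadratic}. Split the first $A_a$ by
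applying (iii) to $(D_i,C_i)$, and the second by applying it to
$(D_j,C_j)$. Up to a constant factor the term becomes
\[
N\Lambda_t^2\Tr\big(D_j'^{1/2}\cE_{ji}C_i'^{1/2}\;U\;
D_i'^{1/2}\cE_{ij}C_j'^{1/2}\;U'\big)
\]
with contractions $U,U'$. Each entry of the two weighted error matrices is
$N^{-1}\delta_t$ of an admissible tuple, whose last contraction is a matrix
unit. The two lengths add up to $k+2$. For the terms with $Y$ we apply
(iii) to $(D_i,C_i)$ and then to $(D_i',C_i)$, with the same result. By
\eqref{apriori}, the integral of \eqref{quadratic} is
\[
\lesssim\eps\lambda^{k+2}\le\lambda^{k-2}.
\]

The same splitting, with (i) for the free factor, bounds the remaining
terms of \eqref{linear} by $O(\Lambda_t^2\lambda^{k-1})$. We need a second
bound for them. By \eqref{twopoint} and \eqref{lyap},
\[
\sum_a\tau(A_a^*\bR^*D_j\bR A_a)\le\frac{D_j}{u-t},\qquad
\sum_a\tau(A_a\bR C_i\bR^*A_a^*)\le\frac{C_i}{u-t}.
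\]
Since $\tau$ is faithful, we can therefore write
\begin{equation}\label{ys}
D_j^{1/2}\bR A_a=y_aD_j^{1/2},\qquad A_a\bR C_i^{1/2}=C_i^{1/2}y_a',
\end{equation}
where $\|y_a\|_2^2$ and $\|y_a'\|_2^2$ are at most $m/(u-t)$. Thus
\[
\Psi(\bS_{ij})=C_i^{1/2}\Big(\sum_a\tau(y_a'U_i\cdots U_{j-1}y_a)\Big)D_j^{1/2},
\]
where the dots stand for free letters and contractions. By (i) and the
Cauchy--Schwarz inequality, the middle factor has norm $\lesssim1/(u-t)$.
So the integral of the remaining terms of \eqref{linear} is
\[
\lesssim\lambda^{k-1}\int_0^u\min\{N^2,(u-t)^{-1}\}\,dt\lesssim\lambda^{k-1}\log N .
\]

The quadratic variation of $\cM$ has density $\sum_a\tr(\zeta_a\zeta_a^*)$.
After splitting $A_a$, this is $\Lambda_t^2/N$ times a sum of $O(1)$ chains
of length $2k+2$. So it differs from its free counterpart by
$O(\Lambda_t^2\lambda^{2k+2}/N)$, and the free counterpart is
$O(\Lambda_t^2)$. The latter is also $O(1/(u-t))$. Indeed, by \eqref{ys},
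\[
\Tr_m(\bR B_j\cdots B_{j-1}\bR A_a)
=\Tr_m(D_j^{1/2}\bR C_j^{1/2}U_j\cdots U_{j-1}y_a).
\]
Hence the quadratic variation at time $u$ is
$\lesssim\log N+\eps\lambda^{2k+2}\lesssim\lambda^{2k-2}\log N$.

We have $\delta_0=0$. By the exponential martingale inequality, the event
that $\mathsf H(u)$ holds and $|\delta_u|>\lambda^{k-1}(\log N)^2$ therefore
has probability $O(N^{-n})$ for every $n$. This is uniform in $u$ and in the
tuple.

\emph{Step 3: all tuples at once.} The quantity $\delta_u$ is linear in
$B_1\otimes\dots\otimes B_k$, which lies in a space of dimension $m^{2k}$. A
bounded subset of that space contains a basis of its span in which all its
elements have coefficients of modulus at most $2$: choose a basis whose
determinant is at least half of the supremum. Apply this to the admissible
tensors of norm at most $b$. The resulting probability bound does not
depend on $b$, so we may let $b\to\infty$. We find that for each $u$, with
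overwhelming probability,
\begin{equation}\label{improve}
\mathsf H(u)\quad\Longrightarrow\quad\Delta_k(u)\le\lambda^{k-1/2}
\quad\text{for all }k\le\ell .
\end{equation}

\emph{Step 4: short times.} With overwhelming probability, for all
multiples $u$ of $N^{-12}$, we have both \eqref{improve} and
$\|X_i(t)-X_i(u)\|\le N^{-5}$ for $u\le t\le u+N^{-12}$. Work on this event
and assume $\mathsf H(u)$. For such $t$ put
\[
H=L_u(X(u))-L_t(X(t))=A\cdot(X(t)-X(u))-(t-u)\sum_iA_iA_i .
\]
Let $(D,C)\in\cW_u$. Repeated use of (iii) gives, for a constant $c'$,
\[
\|D^{1/2}R_u(HR_u)^nC^{1/2}\|\le c'\lambda\,(c'\lambda N^{-4})^n .
\]
Here the factor $1=\tau(\bR_u)$ between two adjacent $A_i$ is estimated by
(i). Taking $D$ and $C$ invertible, we see that the Neumann series for $R_t$
converges. Moreover $\|D^{1/2}(R_t-R_u)C^{1/2}\|\lesssim\lambda^2N^{-4}$ for all
$(D,C)\in\cW_u$, and the same argument applies to $\bR_t$.

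By (ii), every weight in $\cW_t$ is dominated by a constant multiple of a
weight in $\cW_u$. Thus $\Delta_k(t)\lesssim\Delta_k(u)+\lambda^{k-1}$ for
$k\le\ell$. By \eqref{improve}, $\mathsf H(u+N^{-12})$ holds if $N$ is large.
Since $\mathsf H(0)$ is certain, induction gives $\mathsf H(1)$.
\end{proof}

Put $\xi_i(t)=\re\Tr_m(A_iR_t)\in M_N$ and
$\bxi_i(t)=\re\Tr_m(A_i\bR_t)\in\cA$, where $\re y=(y+y^*)/2$.

\begin{corollary}\label{logdet}
Under the assumptions of Theorem \ref{chains},
\begin{multline}\label{martingale}
\log|\det L_1(X)|-N\Tr\tau\log|L_1(s)|\\
=-\sum_i\int_0^1\Tr\big(\xi_i(t)\,dX_i(t)\big)+O_\prec(\eps).
\end{multline}
We have $\sup_t\|\xi_i(t)\|\prec N$ and
$\int_0^1\tau(\bxi_i(t)^2)\,dt\lesssim\log N$. If $A'$ is a second such tuple,
then
\begin{equation}\label{bracket}
\int_0^1\big|\tr\big(\xi_i(t)\xi_i'(t)\big)-\tau\big(\bxi_i(t)\bxi_i'(t)\big)\big|\,dt
\prec\eps+\eps'.
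\end{equation}
\end{corollary}

\begin{proof}
By It\^o's formula, the martingale part of $\log\det L_t(X(t))$ is
$-\Tr(R\,A\cdot dX)$. Its drift is
\begin{multline*}
N\Tr\big((1+Y)\Psi(1)\big)-\tfrac N2\Tr\big((1+Y)\Psi(1+Y)\big)\\
=\tfrac N2\Tr\Psi(1)-\tfrac N2\Tr\big(Y\Psi(Y)\big).
\end{multline*}
By (iv), the last term is $O(\Lambda_t^2\Delta_1(t)^2/N)$. With
\eqref{freedet} this proves \eqref{martingale}.

Again by (iv), $\Tr_m(A_iR_t)=\Lambda_t\Tr_m(U_ix)$ for a letter $x$. This
gives the bound on $\|\xi_i\|$. It also gives \eqref{bracket}, by applying
the theorem to chains of length two for the direct sum of $A$, $A'$, and
their adjoints. Finally, $\|\Tr_m(A_i\bR_t)\|_2^2$ is $O(\Lambda_t^2)$ by (i).
By \eqref{series} it is also at most
\[
\sum_{n\ge0}t^n\sum_{|w|=n+1}|\Tr A_w|^2\le\frac{m^2}{1-t},
\]
because the inner sum is the trace of the linear map $\Phi^{n+1}$. The
minimum of these two bounds has integral $O(\log N)$.
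\end{proof}

\section{Proofs of Theorems \ref{main1} and \ref{main2}}

It remains to construct weights. We do so first for an arbitrary pencil,
and then, with a better rate, away from a finite set of energies.

\subsection{Arbitrary energies}

\begin{proposition}\label{universal}
Let $0<\eta\le1$, and suppose in Lemma \ref{factor} that $\|K_i\|\le c_0$ and
$\|G\|\le c_0/\eta$. Then $A$ is controlled with a constant $c=c(m,r,c_0)$
and the rate
\[
\Lambda_t=c\min\{\eta^{-1},(1-t)^{-2}\},\qquad\text{so that}\qquad
\int_0^1\Lambda_t^2\,dt\lesssim\eta^{-3/2}.
\]
The weight $(\eta1,\eta MM^*)$ belongs to $\cW_1$.
\end{proposition}

\begin{proof}
Let $(D_t,C_t)$ be the transport of $(\eta1,\eta MM^*)$ from $1$ to $t$. Call a
weight \emph{small} at time $t$ if
\[
1-t\ge\sqrt\eta\qquad\text{and}\qquad\ff_{D,C}(t^+)\le(1-t)^3 .
\]
Let $\cW_t$ consist of the small weights and of the weights with $D\le D_t$
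and $C\le C_t$. For the second kind it suffices to check the conditions at
$(D_t,C_t)$.

(i) Since $\bR_1M=G$, Lemma \ref{transport} gives
$\|D_t^{1/2}\bR_tC_t^{1/2}\|\le2c_0$. For a small weight, \eqref{haagerup} and
the Cauchy--Schwarz inequality give
\[
\|D^{1/2}\bR_tC^{1/2}\|^2\le\ff_{D,C}(t^+)\sum_n(n+1)^2(t/t^+)^n\lesssim1.
\]

(ii) The transport of $(D_u,C_u)$ is $(D_t,C_t)$. Let $(D,C)$ be small at time
$u$. Then
\[
\ff_{D^{t,u},C^{t,u}}(t^+)=\Tr\big(D\,h(\Phi)(1-u\Phi)^{-1}C\big),\qquad
h(x)=\frac{1-tx}{1-ux}\cdot\frac{1-tx}{1-t^+x}.
\]
The Taylor coefficients of $h$ are non-negative. Put
$y=(u^+)^+=(3+u)/4$. The $n$-th coefficient of $h(x)/(1-ux)$ is at most
$y^nh(1/y)$, and
\[
h(1/y)=\frac{(y-t)^2}{(y-u)(y-t^+)}\le\frac{16}3\cdot\frac{1-t}{1-u}.
\]
By Lemma \ref{doubling}, $\ff_{D,C}(y)\lesssim(1-u)^3$. Hence
\[
\ff_{D^{t,u},C^{t,u}}(t^+)\lesssim(1-t)(1-u)^2\le(1-t)^3 .
\]

(iii) and (iv). If $1-t<\sqrt\eta$, then $A_i=MK_i$ splits through $C_t,D_t$,
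because $C_t\ge\eta MM^*$ and $D_t\ge\eta1$. These matrices are invertible.
This settles both conditions for such $t$.

Now let $1-t\ge\sqrt\eta$, so that $\Lambda_t=c(1-t)^{-2}$. For any $D'>0$ put
$C'=\Lambda_t^{-2}\Phi(D'^{-1})$. Writing $A_i=(A_iD'^{-1/2})D'^{1/2}$ shows
that $A$ splits through $C',D'$. With $D^\circ=\Phi^*(1-t^+\Phi^*)^{-1}D$ we
have
\[
\ff_{D,C'}(t^+)=\Lambda_t^{-2}\Tr(D^\circ D'^{-1}).
\]
So if $(1-t)D^\circ\lesssim D'$ and $c$ is large enough, then $(D,C')$ is small.
We have to find such a $D'$ with $(D',C)\in\cW_t$.

For $(D,C)=(D_t,C_t)$ take $D'=D_t$. Since $D_{t^+}\le D_t\le2D_{t^+}$,
inequality \eqref{lyap} gives $(1-t)D^\circ\le4D_t$. The small weight
$(D_t,C')$ also verifies (iv).

If $(D,C)$ is small, then Lemma \ref{doubling} gives
\[
\ff_{D^\circ,C}(t^+)=\ff_{D,C}'(t^+)\le c_1(1-t)^2
\]
with $c_1=c_1(m)$. Take $D'=(1-t)(D^\circ+\beta1)/(2c_1)$. For $\beta>0$
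sufficiently close to $0$, the weight $(D',C)$ is small.
\end{proof}

\subsection{Regular energies}

Fix a linearization of $P$. For $z$ in the upper half-plane $\CC^+$, Lemma
\ref{factor} provides $M(z)$, $A(z)$, $\Phi_z$, and $\Psi_z$. Call $E\in\RR$
\emph{regular} if $M$ continues holomorphically to a neighbourhood of $E$
and $1-\Psi_E$ is invertible. By \eqref{dyson}, $M(E)$ is then invertible. We
define $\Sigma(P)$ to be the set of real points which are not regular.

This set is finite, as in \cite{GHW}. Indeed, the derivative of the left
side of \eqref{dyson} with respect to $M$, in the direction $BM$, is
$M^{-1}(1-\Psi_z)(B)M$. It is invertible for $z\in\CC^+$, because $A(z)$ is
stable. So $M(z)$ is an isolated solution of a polynomial system, and its
entries are algebraic functions of $z$. They continue across all but
finitely many real points. The non-zero algebraic function
$\det(1-\Psi_z)$ has finitely many zeros.

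\begin{proposition}\label{regular}
Let $z\in\CC^+$ vary in a bounded set at positive distance from $\Sigma(P)$,
and put $\varrho_t=1-t+\im z$. Then
\begin{equation}\label{regbounds}
\|\bR_t\|\lesssim\varrho_t^{-1},\qquad
\|(1-t\Phi_z)^{-1}\|+\|(1-t\Phi_z^*)^{-1}\|\lesssim\varrho_t^{-1}.
\end{equation}
The tuple $A(z)$ is controlled with a fixed constant $c$ and the rate
$\Lambda_t=c/\varrho_t$, so that $\int_0^1\Lambda_t^2\,dt\lesssim1/\im z$.
\end{proposition}

\begin{proof}
The matrices $M$ and $M^{-1}$ are bounded on our set. Lemma
\ref{transport} and \eqref{trivial} give
$\|\bR_t\|\le2\|\bR_1\|\lesssim1/\im z$. For the first bound it thus suffices,
by compactness, to show $\|\bR_t\|\lesssim1/(1-t)$ for $z$ near a regular
point $E$.

Put $H(z)=\im M(z)^{-1}$. We have $H(z)\ge0$, since $\im Z(z)\ge0$ implies
$\im M(z)\le0$. At $z=E$, equation \eqref{dyson} and the identity
$\im M=-M^*HM$ give $H=\Phi^*(H)$. So $\mathcal K=\ker H(E)$ is invariant under
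the $A_i=A_i(E)$.

We claim that the restriction of $A$ to $\mathcal K$ is stable. By
continuity, $\Phi_E$ has spectral radius at most $1$. The spectral radius of
a positive map is an eigenvalue with a positive semidefinite eigenvector
\cite{EH}. So if the claim fails, then $\Phi(C)=C$ for some non-zero $C\ge0$
with range in $\mathcal K$. On $\mathcal K$ the matrices $M^{-1}$ and
$(M^*)^{-1}$ agree. Applying both to $A_iC$ gives $M^*K_iC=A_iC$, hence
$CA_i^*=CK_iM$. Therefore $C=\sum_iMK_iCK_iM$. This says that $CM^{-1}$ is
fixed by $\Psi_E$, which contradicts regularity.

Let $\Pi_z$ be the spectral projection of $H(z)$ for the eigenvalues which
tend to $0$ as $z\to E$. It converges to the projection onto $\mathcal K$.
Consider
\[
T=M(z)^{-1}L_t(\sqrt t\,s)=tZ(z)+(1-t)M(z)^{-1}-\sqrt t\,K\cdot s .
\]
By the claim and by continuity, $\|T\Pi_z\psi\|\gtrsim\|\Pi_z\psi\|$ for all
vectors $\psi$, all $t\in[0,1]$, and $z$ near $E$. If $\psi$ is a unit vector,
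then $\im T\ge(1-t)H(z)$ gives
\[
\|T\psi\|\gtrsim(1-t)\|(1-\Pi_z)\psi\|^2 .
\]
If $\|(1-\Pi_z)\psi\|$ is below a small constant, the former bound gives
$\|T\psi\|\gtrsim1$, as $T$ is bounded. Otherwise the latter gives
$\|T\psi\|\gtrsim1-t$. This proves the first bound in \eqref{regbounds}.

Put $\ff=\ff_{1,1}$ and apply Lemma \ref{transport} with $D=C=1$ and $t=0$.
Since $\bR_0=1$, we get
\[
(u\ff(u))'=\Tr\big((1-u\Phi)^{-2}1\big)=\Tr(D^{0,u}C^{0,u})
\le4m\|\bR_u\|^2\lesssim\varrho_u^{-2}.
\]
Integration gives $\ff(u)\lesssim\varrho_u^{-1}$. A completely positive map
attains its norm at $1$, so the second bound follows.

Finally let $\cW_t=\{(D,C):\|D\|\,\|C\|\le\varrho_t^2\}$. Condition (i) is
the first bound. The second shows that transport multiplies each of the
two norms by $O(\varrho_t/\varrho_u)$, which gives (ii). For (iii) choose
$\beta>0$ with $\|D\|\le\beta\varrho_t$ and $\|C\|\le\varrho_t/\beta$, and take
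$D'=\beta\varrho_t1$ and $C'=\beta^{-1}\varrho_t1$. For (iv) take
$D=C=\varrho_t1$.
\end{proof}

\subsection{Proof of Theorem \ref{main1}}

We may assume $\kappa<\gamma/4$, and it suffices to obtain the error
$O(N^{3\kappa}\eps)$. We first write the test functions as superpositions of
logarithms. Let $\chi$ be a smooth even function, supported in $[-1,1]$ and
equal to $1$ near $0$. For $f$ of scale $\eta$ put
\[
\hat f(x+iy)=\chi(y/\eta)\sum_{j=0}^n(-1)^jf^{(2j)}(x)\frac{y^{2j}}{(2j)!}.
\]
Let $\mu_f$ be the signed measure on $\CC^+$ with density
$\pi^{-1}(\partial_x^2+\partial_y^2)\hat f$. This density is
$O(\eta^{-2}(y/\eta)^{2n})$, so $\mu_f$ has bounded total variation. Since
$\hat f$ is even in $y$, Green's formula gives
\begin{equation}\label{potential}
f(x)=\int_{\CC^+}\log|z-x|\,d\mu_f(z),\qquad\mu_f(\CC^+)=0 .
\end{equation}
Choose $n$ large. Then the region $\im z<\eta N^{-\kappa}$ contributes
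$O(N^{-3}(1+|x|))$ to $f(x)$ and $O(N^{-3})$ to $f'(x)$. Its effect on $v_j$,
and on $F_j$ in every $L^q$, is $O(N^{-2})$, while $\eps\ge1/N$. We discard
this region.

Let $\omega$ be the measure on pairs $(j,z)$ given by the remaining parts of
the $\theta_j\mu_{f_j}$. For each pair, Lemma \ref{factor} applied to the
linearization of $P_j$ at $z$ gives a tuple $A$ and a pencil $L_1$. By
\eqref{lindet},
\[
F:=\sum_j\theta_jF_j
=\int\big(\log|\det L_1(X)|-N\Tr\tau\log|L_1(s)|\big)\,d\omega(j,z).
\]
By \eqref{trivial} and Propositions \ref{universal} and \ref{regular}, all
these tuples are controlled with a common constant. Their rates satisfy
$\Lambda_t\le N$ and
\[
\frac1N\int_0^1\Lambda_t^2\,dt\lesssim N^{3\kappa/2}\eps\le N^{-\gamma/2}.
\]
So Corollary \ref{logdet} applies uniformly in $(j,z)$.

Redefine $\xi_i(t)$ to be $0$ whenever it does not exist or has norm larger
than $N^2$. For each $(j,z)$ this changes nothing with overwhelming
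probability. Put
\[
\Xi_i(t)=-\int\xi_i(t)\,d\omega,\qquad
\boldsymbol\Xi_i(t)=-\int\bxi_i(t)\,d\omega,
\]
\[
\cM_t=\sum_i\int_0^t\Tr(\Xi_i\,dX_i),\qquad
b(t)=\sum_i\tau\big(\boldsymbol\Xi_i(t)^2\big).
\]
All terms in \eqref{martingale} and \eqref{bracket} now have $L^q$ norms
bounded by a power of $N$. So these estimates also hold in $L^q$, with an
extra factor $N^{\kappa/2}$. By the stochastic Fubini theorem and Minkowski's
inequality, for every $q<\infty$,
\begin{equation}\label{lq}
\|F-\cM_1\|_{L^q}+\Big\|\int_0^1\Big|\sum_i\tr\Xi_i(t)^2-b(t)\Big|\,dt\Big\|_{L^q}
\lesssim N^{2\kappa}\eps .
\end{equation}

Next we identify $\sigma^2=\int_0^1b(t)\,dt$. Differentiating \eqref{lindet}
in $x$ at $s$ gives $g_i(\log|z-\cdot\,|,P_j)=-\bxi_i(1)$. By \eqref{series},
$\bxi_i(t)\Omega=\Gamma_t\bxi_i(1)\Omega$. So \eqref{vinner} shows that
\[
\sigma^2=\Big\|\sum_j\theta_jv_j\Big\|_{\rm cyc}^2 .
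\]
By Corollary \ref{logdet}, $\sigma^2\lesssim\log N$.

Put $h_t(x)=\EE\,h\big(x+(\int_t^1b)^{1/2}\zeta\big)$. It\^o's formula gives
\[
\EE\,h(\cM_1)-\EE\,h(\sigma\zeta)
=\frac12\,\EE\int_0^1h_t''(\cM_t)\Big(\sum_i\tr\Xi_i(t)^2-b(t)\Big)dt .
\]
By \eqref{lq} and the Burkholder--Davis--Gundy inequality, each moment of
$\sup_t|\cM_t|$ is bounded by a power of $\log N$. Hence the right side is
$O(N^{3\kappa}\eps)$, and so is $\EE\,h(F)-\EE\,h(\cM_1)$. This proves
\eqref{clt}. The statements on cumulants follow by taking monomials for $h$
and polarizing in $\theta$. \qed

\subsection{Proof of Theorem \ref{main2}}

We may assume that $\gamma$ is small. Put $\eta=N^{-2/3+\gamma}$, and let
$E\in\RR$ satisfy $\dist(E,\spec P(s))\ge\eta/2$. By \eqref{trivial},
Proposition \ref{universal} applies to $Z(E)-K\cdot s$. So Theorem
\ref{chains} holds with $\eps\lesssim N^{-3\gamma/2}$. The letter at time $1$
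with weight $(\eta1,\eta MM^*)$ has norm
\[
\eta\|R_1M\|=\eta\|(Z(E)-K\cdot X)^{-1}\|.
\]
Hence $\|(E-P(X))^{-1}\|\prec1/\eta$. With overwhelming probability there is
thus no eigenvalue within $1/N$ of $E$. Also $\|P(X)\|=O(1)$ with
overwhelming probability. A union bound over a grid of mesh $1/N$ proves the
inclusion.

For the second claim we pass to the self-adjoint polynomial
$P=\left(\begin{smallmatrix}0&Q\\Q^*&0\end{smallmatrix}\right)$. It remains to
find an eigenvalue of $P(X)$ near $E=\|P(s)\|$. Let $\mu$ be the distribution
of $P(s)$. Let $T$ be the Chebyshev polynomial of degree
$n=\lceil\eta^{-1/2}(\log N)^2\rceil$ for the interval $[-E-1,E-\eta]$,
normalized to have maximum $1$ there. By \eqref{haagerup},
\[
T(E)^2\le\|T(P(s))\|^2\lesssim n^3\|T(P(s))\|_2^2
\lesssim n^3\big(1+T(E)^2\mu([E-\eta,E])\big).
\]
Since $T(E)$ grows faster than any power of $N$, it follows that
\[
N\mu([E-\eta,E])\gtrsim Nn^{-3}\gtrsim N^\gamma .
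\]
Choose $f\ge0$ of scale $\eta$, equal to $1$ on $[E-\eta,E]$ and supported in
$[E-2\eta,E+\eta]$. The moment bounds in Theorem \ref{main1} give $F\prec1$.
So $\Tr f(P(X))>0$ with overwhelming probability. \qed

\section{The variance in the bulk}

Finally we evaluate the norm in cyclic Fock space on short scales. Write
$v_z=v(\log|z-\cdot\,|,P)$ for $z\in\CC^+$. By \eqref{vinner} and
\eqref{series}, and after summing the logarithmic series,
\begin{equation}\label{kernel}
\begin{split}
\la v_z,v_w\ra_{\rm cyc}=&-\frac12\log\Big|\det\Big(1-\sum_iA_i(z)\otimes
\overline{A_i(w)}\Big)\Big|\\
&-\frac12\log\Big|\det\Big(1-\sum_iA_i(z)\otimes A_i(w)^T\Big)\Big|.
\end{split}
\end{equation}
Formulas of this kind are known on the global scale; see \cite{DMB} for
block Gaussian matrices and \cite{JRR} for unitary pencils.

\begin{proposition}
For all but finitely many $E\in\spec P(s)$ there is an integer $\nu(E)$ with
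$1\le\nu(E)\le\dim\ker(1-\Phi_E)$ such that, for every real
$g\in C_c^\infty(\RR)$,
\[
\lim_{\eta\to0}\Big\|v\Big(g\Big(\frac{\cdot-E}\eta\Big),P\Big)\Big\|_{\rm cyc}^2
=\frac{\nu(E)}{4\pi^2}\iint\Big(\frac{g(x)-g(y)}{x-y}\Big)^2dx\,dy .
\]
\end{proposition}

\begin{proof}
Consider a maximal interval of regular points. Near its diagonal, the first
determinant in \eqref{kernel} is a non-zero holomorphic function of
$(z,\bar w)$. Write it as $(z-\bar w)^\nu a(z,\bar w)$ with $\nu$ maximal. Then
$a(x,x)$ is a non-zero algebraic function, and we exclude its finitely
many zeros. At $z=w=E$ the second determinant is $\det(1-\Psi_E)\ne0$. So
near $(E,E)$ the kernel \eqref{kernel} is $-\frac\nu2\log|z-\bar w|$ plus a
continuous function.

The measure in \eqref{potential} for $g((\cdot-E)/\eta)$ is the image of
$\mu_g$ under $z\mapsto E+\eta z$, and it has total mass zero. Hence the limit
is
\[
-\frac\nu2\iint\log|z-\bar w|\,d\mu_g(z)\,d\mu_g(w)
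=\frac\nu2\int_0^\infty\Big|\int e^{i\alpha z}d\mu_g(z)\Big|^2\frac{d\alpha}\alpha .
\]
By Green's formula the inner integral equals
$-\frac\alpha\pi\int g(x)e^{i\alpha x}dx$. Plancherel's theorem gives the stated
expression.

If $\nu=0$, then $1$ is not an eigenvalue of $\Phi_E$, so $A(E)$ is stable by
\cite{EH}. Then $Z(E)-K\cdot s$ is invertible and $E\notin\spec P(s)$. Thus
$\nu\ge1$. By \eqref{regbounds}, all eigenvalues of $1-\Phi_{E+iy}$ have modulus
$\gtrsim y$. So $\nu$ is at most the algebraic multiplicity of the eigenvalue
$1$ of $\Phi_E$. This eigenvalue is semisimple, because \eqref{regbounds}
also gives $\|(1-t\Phi_E)^{-1}\|\lesssim1/(1-t)$.
\end{proof}

Together with Theorem \ref{main1}, this shows that outside a finite set the
limiting mesoscopic variance of any matrix polynomial is an integer multiple
of the GUE variance. Multiples larger than one occur: for $P=x_1^2$ the two
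preimages of $E$ give $\nu=2$. For a scalar polynomial which is not
composite, \cite[Proposition 3.3]{GHW} shows that, for a minimal
linearization, $\ker(1-\Phi_E)$ is one-dimensional at all but finitely many
bulk energies. In that case $\nu=1$.

\end{document}
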